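\documentclass{amsart}
\usepackage{amssymb, amsmath, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\okdvn}{\mathcal{O}_{\kappa,\cdot,v}^{\cdot,D,\cdot}(n)}
\newcommand{\iokdvn}{\mathcal{IO}_{\kappa,\cdot,v}^{\cdot,D,\cdot}(n)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Orbifold diffeomorphism finiteness and its failure]{Orbifold diffeomorphism finiteness and its failure under geometric constraints}
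\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Keywords:} Orbifold, finiteness theorem, positive curvature, exotic sphere}
\thanks{{\it 2020 Mathematics Subject Classification:} Primary 53C23; Secondary 53C20, 57R18, 58J53.}

\begin{abstract}
Closed $n$-dimensional orbifolds with lower bounds on sectional curvature and volume and an upper bound on diameter are known to fall into finitely many homeomorphism types. We show that if $n\neq4$ and the singular points are isolated, then they fall into finitely many orbifold diffeomorphism types. We then show that diffeomorphism finiteness is false for general orbifolds in every dimension $n\geq 11$. In dimension $11$ the counterexamples have sectional curvature at least $1$ and are quotients of homotopy spheres by involutions. The same construction shows that all homotopy $7$-spheres converge, with curvature at least $1$ and without collapse, to a single Alexandrov space of diameter $\pi$. Thus the smooth version of Perelman's stability theorem fails for manifolds as well.
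\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

A finiteness theorem says that certain bounds on the geometry of a space leave only finitely many possibilities for its topology. For manifolds, the passage from homeomorphism types to diffeomorphism types in such a theorem is usually automatic outside dimension four. In this paper we ask what becomes of that passage for orbifolds.

Cheeger \cite{Ch} proved diffeomorphism finiteness for closed manifolds with two-sided bounds on sectional curvature, a lower bound on volume, and an upper bound on diameter. Grove, Petersen, and Wu \cite{GPW} removed the upper curvature bound. Their work, Perelman's stability theorem (see \cite{K}), and smoothing theory \cite{KS} give finitely many diffeomorphism types in each dimension $n\neq 4$. Dimension four is treated by Pro and Wilhelm in \cite{PW}.

For orbifolds with no upper curvature bound, Proctor and Stanhope \cite{PrSt} obtained diffeomorphism finiteness in dimension two. Proctor \cite{Pr} proved homeomorphism finiteness in all dimensions when the singular points are isolated, and Harvey \cite{Ha} removed the hypothesis on the singular set. Our first result strengthens the conclusion of Proctor's theorem.

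\begin{theorem}\label{finite}
Let $\kappa\in\R$, $D>0$, $v>0$, and $n\neq 4$. Up to orbifold diffeomorphism, there are only finitely many closed $n$-dimensional Riemannian orbifolds with sectional curvature at least $\kappa$, diameter at most $D$, volume at least $v$, and only isolated singular points.
\end{theorem}

\begin{corollary}\label{spectral}
A collection of Laplace isospectral closed orbifolds of dimension $n\neq4$, with a common lower bound on sectional curvature and only isolated singular points, contains only finitely many orbifold diffeomorphism types.
\end{corollary}

In view of Harvey's theorem, one would like to remove the hypothesis on the singular set here too. This would be the full orbifold version of the Grove--Petersen--Wu theorem. Our main result is that this statement is false, even in positive curvature.

\begin{theorem}\label{infinite}
There exist $v>0$ and closed $11$-dimensional Riemannian orbifolds $O_1,O_2,\dots$ with
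\[
\sec O_d\geq 1,\qquad \operatorname{diam}O_d\leq\pi,\qquad \vol O_d\geq v,
\]
no two of which are orbifold diffeomorphic. Each $O_d$ is the quotient of a homotopy sphere by an isometric involution whose fixed point set is $S^3$.

Moreover, for every $n\geq 11$ there are infinitely many orbifold diffeomorphism types of closed $n$-dimensional orbifolds with nonnegative sectional curvature, a common upper bound on diameter, and a common positive lower bound on volume.
\end{theorem}

The construction also bears on two questions about manifolds. The diffeomorphism stability question (see \cite{PW}) asks whether the terms of a noncollapsing Gromov--Hausdorff convergent sequence with a lower curvature bound are eventually diffeomorphic. Grove and Wilhelm \cite{GW} showed that a positive answer would upgrade the Grove--Shiohama theorem \cite{GS}, so that $\sec\geq1$ and diameter greater than $\pi/2$ would characterize the standard smooth sphere. Both statements are false.

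\begin{theorem}\label{stability}
There is $\lambda>0$ such that every homotopy $7$-sphere carries a sequence of metrics with $\sec\geq 1$ converging to the spherical suspension of the round $6$-sphere of radius $\lambda$. In particular, every exotic $7$-sphere has metrics with $\sec\geq1$ and diameter arbitrarily close to $\pi$.
\end{theorem}

The closest earlier geometric work is that of He, Liu, and Yau \cite{HLY}, who construct positively curved metrics on all homotopy $7$-spheres. They use quotients of principal $S^3$-bundles, of the type studied in \cite{GM}, \cite{Du}, and \cite{Sp}, equipped with warped connection metrics over two disks. Galaz-Garc\'ia \cite{GG} extends the method to other dimensions. Deng, Hu, and Zhang \cite{DHZ} treat $11$-spheres defined, as ours are, by gauge transformations of the quaternionic Hopf bundle. Section~\ref{families} is a version of this method for families, and we prove everything that we need from it.

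The new point is a volume bound that does not deteriorate as the twisting increases. We use the method of \cite{HLY} only once, to produce a fixed compact family of positively curved $8$-spheres. We turn it into a family of positively curved $9$-disks over $S^2$, pull this back by a map $S^2\to S^2$ of degree $d$, and insert the result in a very thin tube around a $2$-sphere. The degree affects how thin the tube must be, but it does not affect the limit space.

We do not settle the case $n=4$ of Theorem~\ref{finite}, nor the question of diffeomorphism finiteness for orbifolds with non-isolated singularities in dimensions below $11$.

Section~\ref{background} fixes notation and collects the results we quote. Section~\ref{isolated} contains the topology needed for Theorem~\ref{finite}. Sections~\ref{families} and~\ref{limit} construct the metrics, and Section~\ref{involutions} distinguishes the involutions. The results above are deduced in Section~\ref{mainproofs}.

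\section{Background}\label{background}

\subsection{Riemannian orbifolds}

Our orbifolds are closed, connected, and effective, and reflections are allowed in the local groups, as in \cite{Pr}. An \textit{orbifold homeomorphism} (resp.\ \textit{diffeomorphism}) is a homeomorphism of underlying spaces that lifts locally to equivariant homeomorphisms (resp.\ diffeomorphisms) of charts. We write $\okdvn$ for the class of $n$-dimensional Riemannian orbifolds with $\sec\geq\kappa$, diameter at most $D$, and volume at least $v$. The subclass with only isolated singular points is $\iokdvn$.

\begin{theorem}[\cite{Pr}, \cite{Ha}]\label{homeo}
The class $\okdvn$, and in particular $\iokdvn$, contains finitely many orbifold homeomorphism types.
\end{theorem}

\subsection{Curvature conventions}

We view the curvature tensor as a quadratic form $\mathcal R$ on bivectors, so that $\mathcal R(\omega,\omega)=\sec(\omega)|\omega|^2$ for decomposable $\omega$. Suppose that a tangent space is split into horizontal and vertical parts. For $X,Y$ horizontal and $U,W$ vertical, we write $\omega=(X+U)\wedge(Y+W)$ as the sum of
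\begin{equation}\label{parts}
\omega_0=X\wedge Y,\qquad \omega_1=X\wedge W-Y\wedge U,\qquad \omega_2=U\wedge W.
\end{equation}

Let $g_1,g_2$ be unit round metrics on spheres. The curvature operator of $dt^2+a(t)^2g_1+b(t)^2g_2$ is diagonal. On bivectors of types $(t,1)$, $(1,1)$, $(t,2)$, $(2,2)$, and $(1,2)$ its eigenvalues are, respectively,
\begin{equation}\label{warped}
-\frac{a''}{a},\qquad \frac{1-a'^2}{a^2},\qquad -\frac{b''}{b},\qquad \frac{1-b'^2}{b^2},\qquad -\frac{a'b'}{ab}.
\end{equation}

\subsection{Gauge maps and twisted spheres}\label{twisted}

Let $G=S^3$ be the group of unit quaternions, with its bi-invariant metric $Q$ of curvature $1$. Let $V$ be an orthogonal representation of $G$ of dimension $m\geq2$, with unit sphere $S(V)$ and unit disk $D(V)$. A \textit{gauge map} is a smooth map $\theta:S(V)\to G$ with $\theta(qx)=q\theta(x)q^{-1}$ for all $q\in G$. Gauge maps form a group $\mathcal G$ under pointwise multiplication. The formula
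\[
\hat\theta(x)=\theta(x)^{-1}x
\]
defines a $G$-equivariant diffeomorphism of $S(V)$, with inverse $x\mapsto\theta(x)x$.

\begin{definition}
Let $k\in\{0,2\}$ and $Z=S^k\times[0,1]$. An \textit{admissible family} is a smooth family of gauge maps $\Theta_z$, $z=(y,\tau)\in Z$, with $\Theta_z=1$ for $\tau$ near $0$ and near $1$. For a smooth map $\phi:S^k\to S^k$, we put $(\phi^*\Theta)_{y,\tau}=\Theta_{\phi(y),\tau}$.
\end{definition}

Let $S=S(\R\oplus V)$, where $G$ acts trivially on $\R$. It is the union of a northern and a southern disk, each a copy of $D(V)$. Regluing the disks by $\hat\Theta_z$ for each $z$ gives a bundle $E(\Theta)\to Z$ with fiber $S$ and a fiberwise action of $G$. It is identified with the product bundle near $\tau=0$ and $\tau=1$. Define the closed $G$-manifold
\begin{equation}\label{three}
M(\Theta)=\bigl(S^k\times D(\R\oplus V)\bigr)\ \cup_{\tau=0}\ E(\Theta)\ \cup_{\tau=1}\ \bigl(D^{k+1}\times S\bigr).
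\end{equation}

When $\Theta=1$, this is the sphere $S(\R^{k+2}\oplus V)$. The south poles of the fibers of $E(1)$ form an annulus $Z$ in $S^{k+1}=S(\R^{k+2})$, and the southern disks are the fibers over $Z$ of an invariant tubular neighborhood of $S^{k+1}$. Extending $\Theta$ by $1$ to all of $S^{k+1}$, we therefore have
\begin{equation}\label{two}
M(\Theta)\cong\bigl(D^{k+2}\times S(V)\bigr)\cup_\Psi\bigl(S^{k+1}\times D(V)\bigr),\qquad \Psi(z,x)=(z,\hat\Theta_z(x)).
\end{equation}
Since $\Psi$ extends over $S^{k+1}\times D(V)$ by coning in each fiber, $M(\Theta)$ is equivariantly homeomorphic to a linear sphere.

\subsection{An invariant of free involutions}

A closed oriented $(4j-1)$-manifold $N$ with a free orientation-preserving involution has an invariant $\rho(N)\in\Q$; see \cite{Hi} and \cite[\S\S6--7]{AS}. It is additive under disjoint union and changes sign with the orientation. If $N$ bounds a compact oriented manifold $W$ over which the involution extends as $T$, then
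\begin{equation}\label{rho}
\rho(N)=\Sign(T,W)-\Sign(W^T\cdot W^T).
\end{equation}
Here $W^T\cdot W^T$ is the transverse self-intersection of the fixed point set. The equivariant signature $\Sign(T,W)$ vanishes if $H^{2j}(W;\Q)=0$.

\section{Smoothing an orbifold with isolated singular points}\label{isolated}

Let $n\geq3$. The link of an isolated singular point is a spherical space form $L=S^{n-1}/\Gamma$. If $n$ is odd, then $\Gamma=\{\pm I\}$, and if $n$ is even, then $L$ is orientable. A based self-map of $L$ is determined up to homotopy by the induced endomorphism of $\Gamma$ and the degree of its lift to $S^{n-1}$ \cite{Ol}. Hence $L$ has finitely many homotopy classes of self-equivalences.

\begin{lemma}\label{hcob}
Let $n\geq3$, $n\neq4$. Up to homeomorphism relative to the first end, there are finitely many topological h-cobordisms with both ends homeomorphic to $L$.
\end{lemma}

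\begin{proof}
For $n=3$, an h-cobordism between projective planes is a product, by the Poincar\'e conjecture and \cite{Li}. For odd $n\geq5$ we have $\Wh(\Z/2)=0$, so every h-cobordism is a product by the topological s-cobordism theorem (\cite{KS}, and \cite{FQ} for $n=5$).

Let $n\geq6$ be even. An h-cobordism is determined, relative to its first end, by its torsion $\xi\in\Wh(\Gamma)$. By duality, the induced homotopy equivalence between its ends has torsion $\pm(\xi+\bar\xi)$; see \cite[\S\S10--11]{Mi} and \cite[Essay III]{KS}. Thus $\xi+\bar\xi$ takes finitely many values. The group $\Wh(\Gamma)$ is finitely generated, and $\bar\xi=\xi$ modulo elements of finite order \cite[\S6]{Mi}. So $\xi$ takes finitely many values.
\end{proof}

\begin{lemma}\label{pseudo}
For $n\geq5$, there are finitely many pseudo-isotopy classes of homeomorphisms of $L$.
\end{lemma}

\begin{proof}
It suffices to consider homeomorphisms homotopic to the identity. Such a homotopy defines an element of the simple topological structure set $\mathcal S$ of $L\times I$ relative to the boundary. Two homeomorphisms that give the same element are pseudo-isotopic. We show that $\mathcal S$ is finite, using the surgery exact sequence (\cite{Wa}, \cite[Essay V]{KS})
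\[
L^s_{n+1}(\Gamma,w)\longrightarrow\mathcal S\longrightarrow[(L\times I)/\partial,\ \mathrm{G/Top}].
\]

The group on the left is finite. For $n$ even it is an odd-dimensional surgery group of a finite group \cite{Wa2}. For $n$ odd it is a surgery group of $\Z/2$ with nontrivial orientation character \cite[Theorem 13A.1]{Wa}.

A normal invariant is determined up to finite ambiguity by its Hirzebruch classes in the groups $H^{4j}(L\times I,\partial;\Q)\cong H^{4j-1}(L;\Q)$, $j\geq1$. These groups vanish unless $4j=n$. In that degree the class measures a difference of signatures, which is zero for a homotopy equivalence. Hence the image of $\mathcal S$ is finite too.
\end{proof}

\begin{proposition}\label{smoothings}
Let $n\geq3$, $n\neq4$. An orbifold homeomorphism class of closed smooth $n$-orbifolds with only isolated singular points contains finitely many orbifold diffeomorphism types.
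\end{proposition}

\begin{proof}
Let $O_1,O_2,\dots$ be in one class. We find two that are diffeomorphic, passing to subsequences freely. Label the singular points compatibly with the homeomorphisms. Since $O(n)$ has finitely many conjugacy classes of subgroups of a given order, we may assume that corresponding points have the same linear model. Removing small linear cone neighborhoods gives compact smooth manifolds $Y_i$. Their boundaries are all identified with one disjoint union $\partial$ of space forms.

Use a homeomorphism $O_1\to O_i$ and shrink the cones in $O_i$. This exhibits $Y_i$ as the union of $Y_1$ and a cobordism lying between two cross sections of product ends. Such a cobordism is an h-cobordism. By Lemma~\ref{hcob}, we may assume that the $Y_i$ are all homeomorphic, by maps respecting the labels of the boundary components.

If $n=3$, the $Y_i$ are then diffeomorphic by the theorems of Moise and Munkres. Every diffeomorphism of $\R P^2$ is isotopic to the identity, so the diffeomorphisms can be made to extend over the cones.

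If $n\geq5$, Lemma~\ref{pseudo} lets us assume that the homeomorphisms restrict on $\partial$ to maps pseudo-isotopic to the identity. After changing them in a collar, they are the identity near $\partial$. The $Y_i$ are now smoothings of one compact topological manifold $Y$ that agree near its boundary. Up to isotopy relative to the boundary, these are classified by $[Y/\partial,\mathrm{Top/O}]$. This set is finite because the homotopy groups of $\mathrm{Top/O}$ are finite \cite[Essays IV and V]{KS}. So two of the $Y_i$ are diffeomorphic by a map that is the identity near $\partial$, and this map extends over the cones.
\end{proof}

\section{Positively curved families of spheres}\label{families}

In this section we put positively curved metrics on the fibers of $E(\Theta)$. The two estimates involved, one over each polar disk, follow the scheme of \cite{HLY}.

\begin{lemma}\label{south}
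Let $(C,g)$ be a compact domain in the unit sphere $S^m$. Let $P\to C$ be a principal $G$-bundle with a connection $A$ whose curvature satisfies $|\Omega|,|\nabla\Omega|\leq c_0$. There is $\Lambda_0=\Lambda_0(m,c_0)>0$ with the following property. If $u:C\to\R$ is smooth and $\Hess u\leq-\Lambda_0g$, then the metric
\[
g+r^2Q(A,A),\qquad r=\ve\exp(\ve^2u),
\]
on $P$ has positive sectional curvature for all $\ve$ below a bound depending only on $m$, $c_0$, and $u$.
\end{lemma}

\begin{proof}
We write $c$ for constants depending only on $m$ and $c_0$. Take $\ve$ so small that $r/\ve$ is close to $1$ and $|d\log r|\leq\ve$. The O'Neill tensors satisfy $|\mathcal A|\leq c\ve$ and $\mathcal T_UW=-\langle U,W\rangle\nabla\log r$. O'Neill's formulas \cite[9.28]{Be} give the following in an adapted orthonormal frame.

The horizontal components of the curvature differ from those of $g$ by at most $c\ve^2$. The vertical planes have curvature $r^{-2}-|d\log r|^2$. Components with exactly one vertical entry are bounded by $cr(|\nabla\Omega|+|\Omega||d\log r|)\leq c\ve$. Those with exactly three are bounded by $c|\mathcal A||d\log r|\leq c\ve^2$. Finally, $|\mathcal R(X\wedge Y,U\wedge W)|\leq c|X\wedge Y||U\wedge W|$, and
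\[
\mathcal R(X\wedge U,Y\wedge W)=-\frac{\Hess r(X,Y)}{r}\langle U,W\rangle+B(X,Y;U,W)+O(|\mathcal A|^2).
\]
Here $B=\pm\langle\nabla_U(\mathcal A_XY),W\rangle$ for basic fields $X,Y$. On each fiber, $\mathcal A_XY$ is a Killing field of length at most $cr$ on a round sphere of radius $r$. Hence $|B|\leq c$, and $B$ is skew in $(X,Y)$ and in $(U,W)$.

Now decompose a plane as in \eqref{parts}. By skewness, the contribution of $B$ to $\mathcal R(\omega_1,\omega_1)$ is $\pm2B(X,Y;U,W)$, which is bounded by $c|\omega_0||\omega_2|$. Also $\Hess r/r=\ve^2\Hess u+\ve^4du^2$. Putting $a_0=|\omega_0|$, $a_1=\ve|\omega_1|$, and $a_2=|\omega_2|/\ve$, we obtain for small $\ve$
\[
\mathcal R(\omega,\omega)\geq\tfrac12a_0^2+(\Lambda_0-c)a_1^2+\tfrac12a_2^2-ca_0a_1-c\ve a_0a_2-c\ve^2a_1a_2.
\]
This form is positive definite if $\Lambda_0>c+c^2$ and $\ve$ is small.
\end{proof}

\begin{proposition}\label{fiberwise}
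For every admissible family $\Theta$, the fibers of $E(\Theta)$ carry a smooth family of $G$-invariant metrics of positive sectional curvature, equal to the unit round metric on $S$ for $\tau$ near $0$ and near $1$.
\end{proposition}

\begin{proof}
\textit{The bundles.} Give $S$ a metric $g=dt^2+f(t)^2g_{S(V)}$, $0\leq t\leq \ell$, with the north pole at $t=0$. We require $f(t)=\sin(\ell-t)$ on the cap $C=\{t\geq \ell-1\}$. The rest of $f$, and $\ell$, are chosen below.

Let $P_z\to S$ be the principal $G$-bundle that is trivialized over the complement of each pole, with transition map $(x,h)\mapsto(x,\Theta_z(x)h)$ from north to south. Here $\Theta_z$ is extended to be independent of $t$. In both trivializations set $q\star(x,h)=(qx,qh)$. This is a well defined free action, and it commutes with the principal action. In each trivialization the quotient map is $(x,h)\mapsto h^{-1}x$, and the two quotient charts differ by $\hat\Theta_z$. Thus $P_z/\star$ is the fiber of $E(\Theta)$ over $z$, and the principal action induces its $G$-action.

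Both product connections are $\star$-invariant. Join them by a fixed cutoff function of $\ell-t$, so that the resulting connection $A_z$ is the northern one outside $C$ and the southern one near the south pole. If $\Theta_z=1$, then $A_z$ is the product connection. By compactness of $Z$, one constant $\Lambda_0$ serves in Lemma~\ref{south} for all $A_z$ over $C$. It does not depend on $f$ outside $C$. Put $\Lambda=2\Lambda_0$.

\textit{The warping functions.} Let $0<\eta\leq\frac12$ and $t_1=\eta\arccos\eta\geq\eta$. Set $f(t)=\eta\sin(t/\eta)$ on $[0,t_1]$, so that $f'(t_1)=\eta$. For a suitable $\ell$, we can join this smoothly to $\sin(\ell-t)$ on $[\ell-1,\ell]$ with $f''<0$ and $f\leq1$. Then $g$ has positive curvature.

Choose a smooth function $u(t)$ on $S$ with $u=\Lambda\cos(\ell-t)$ on $C$, whose derivative $w=u'$ satisfies
\[
0\leq w\leq\Lambda,\qquad w'\leq2\Lambda/\eta\ \text{ on }[0,\eta],\qquad w'\leq0\ \text{ on }[\eta,\ell].
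\]
Give $P_z$ the metric $g+r^2Q(A_z,A_z)$, with $r=\ve\exp(\ve^2u)$. It is invariant under both actions. On $C$ we have $\Hess u\leq-\Lambda_0g$, so for small $\ve$ it has positive curvature over $C$. By O'Neill's formula, it remains to check that the planes orthogonal to the $\star$-orbits have positive curvature outside $C$.

\textit{The estimate outside $C$.} There the metric is $dt^2+f^2g_{S(V)}+r^2Q$. Choose $K$ with $|\xi\cdot x|\leq K|\xi||x|$ for $\xi\in\operatorname{Im}\HH$ and $x\in V$. The orthogonal complement of a $\star$-orbit is the graph of a linear map $J:TS\to TG$ with
\[
J\partial_t=0,\qquad \|J\|^2\leq K^2f^2/r^2\leq 2K^2f^2/\ve^2.
\]
A plane in this graph lies over the span of $\cos\varphi\,\partial_t+\sin\varphi\,X$ and $Y$, where $X,Y$ are orthonormal and tangent to $S(V)$. By \eqref{warped}, and since $|r'|<1$, the value of $\mathcal R$ on the lifted bivector is at least
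\[
\cos^2\varphi\left(-\frac{f''}f-\|J\|^2\Bigl(\frac{r''}r\Bigr)_+\right)+\sin^2\varphi\left(\frac{1-f'^2}{f^2}-2\|J\|^2\Bigl(\frac{f'r'}{fr}\Bigr)_+\right).
\]
We have $r'/r=\ve^2w$ and $r''/r=\ve^2w'+\ve^4w^2$. So it suffices that
\begin{equation}\label{north}
-\frac{f''}{f}>2K^2f^2\bigl((w')_++\ve^2w^2\bigr),\qquad \frac{1-f'^2}{f^2}>4K^2f\,(f')_+\,w.
\end{equation}

On $[0,t_1]$, both left sides equal $\eta^{-2}$, and both right sides are at most $4K^2\Lambda\eta+O(\ve^2)$. On $[t_1,\ell]$ we have $w'\leq0$, so the first inequality holds for small $\ve$. The second is clear where $f'<0$. Where $0\leq f'\leq\eta$, its left side is at least $\frac34$ and its right side is at most $4K^2\Lambda\eta$. Thus \eqref{north} holds on all of $[0,\ell]$, with a uniform margin, if we choose first $\eta$ and then $\ve$ small. The margin takes care of the poles by continuity.

\textit{The ends of the family.} We now have positively curved invariant metrics on all fibers. For $\tau$ near $0$ and $1$ they equal one fixed metric $g_*$ on $S$, the quotient of the warped product $S\times G$. It remains to join $g_*$ to the round metric through such metrics, for we can then insert this path near both ends of $[0,1]$.

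First replace $u$ by $su$, with $s$ decreasing from $1$ to $0$. The inequalities \eqref{north} persist on $[0,\ell]$. Now $r$ is constant, and the quotient metric is a Cheeger deformation of $g$ \cite{Ch2}. It has positive curvature for every constant $r$, depends smoothly on $r^{-2}$, and equals $g$ at $r^{-2}=0$. Finally, rescale $g$ so that $\ell=\pi$ and interpolate linearly between $f$ and $\sin t$. This preserves smoothness at the poles, the inequality $-f''/f>0$, and hence positive curvature.
\end{proof}

\section{Twisted spheres with a common limit space}\label{limit}

Let $N(\Theta)$ be the union of the first two pieces in \eqref{three}. It is a bundle over $S^k$ whose fibers $N_y$ are disks, and $N(\phi^*\Theta)=\phi^*N(\Theta)$. We first give these disks positive curvature by letting the cross sections of a cone vary slowly. This device is familiar from constructions with positive Ricci curvature, such as \cite{Pe} and \cite{CN}.

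\begin{lemma}\label{cone}
The bundle $N(\Theta)\to S^k$ has a smooth family of fiber metrics $h_y$, a horizontal distribution, and a smooth function $\alpha\geq0$, all $G$-invariant, with the following properties.
\begin{enumerate}
\item Each $h_y$ has positive sectional curvature.
\item On each fiber, $\Hess\alpha$ is negative definite and $|\nabla\alpha|\leq\frac12$. The function $\alpha$ is constant along the horizontal distribution and vanishes on the boundary.
\item Near the boundary $S^k\times S$ the distribution is the product one, and $h_y=d\sigma^2+\beta(\sigma)^2g_S$ for $\sigma\leq R$, with $g_S$ the unit round metric. There $\alpha=\alpha(\sigma)$, $\alpha'(R)=-\frac12$, and $0<\beta'(R)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an invariant Ehresmann connection on $E(\Theta)\to Z$ that is the product connection near $\tau=0$ and $\tau=1$. Parallel transport in the $\tau$ direction turns the metrics of Proposition~\ref{fiberwise} into a compact smooth family $g_{y,\tau}$ of metrics on $S$. Their curvature is at least some $c>0$. For $0<\mu<1$, $\nu>0$, and $R=e^{1/\nu}$, set
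\[
h_y=d\sigma^2+\beta(\sigma)^2g_{y,\,\nu\log\sigma},\qquad\beta(\sigma)=\mu\sqrt\sigma,\qquad 1\leq\sigma\leq R.
\]

The error terms below are uniform in $y$, $\sigma$, and $\mu$. The shape operator of the level sets of $\sigma$ is
\[
\mathsf S=\frac1{2\sigma}\bigl(I+\nu\,g^{-1}\partial_\tau g\bigr).
\]
The radial curvature operator is therefore $-\partial_\sigma\mathsf S-\mathsf S^2=(I+O(\nu))/4\sigma^2$. By the Codazzi equation, the components with exactly one radial entry are $O(\nu/\sigma\beta)$. By the Gauss equation, for small $\nu$ the tangential curvatures are at least $c/\beta^2-2/\sigma^2$. This is at least $c/2\beta^2$ if we fix $\mu^2\leq c/4$.

Any plane is spanned by $\cos\varphi\,\partial_\sigma+\sin\varphi\,X$ and $Y$, with $X,Y$ orthonormal and tangential. Its curvature is at least
\[
\frac{\cos^2\varphi}{8\sigma^2}-O(\nu)\frac{|\cos\varphi\sin\varphi|}{\sigma\beta}+\frac{c\sin^2\varphi}{2\beta^2}.
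\]
This is positive for small $\nu$, and we also have $\mathsf S>0$.

Near $\sigma=1$ the cross section is round, with $0<\beta'<1$ and $\beta''<0$. We can therefore extend $\beta$ to an interval $[\sigma_0,R]$ so that $d\sigma^2+\beta^2g_S$, $\sigma_0\leq\sigma\leq1$, is a smooth positively curved disk. This is the metric on the first piece of \eqref{three}. Put
\[
\alpha=\frac{(R-\sigma_0)^2-(\sigma-\sigma_0)^2}{4(R-\sigma_0)}.
\]
Then $\Hess\alpha=\alpha''d\sigma^2+\alpha'\mathsf S$ is negative definite. As horizontal distribution, take the lift of $TS^k$ by the Ehresmann connection, extended by the product distribution over the first piece.
\end{proof}

The next lemma is the source of the uniformity in Theorem~\ref{infinite}. It places no restriction on how fast the fiber metrics vary or on the curvature of the horizontal distribution.

\begin{lemma}\label{tube}
Let $(F,g_F)$ be a round $2$-sphere of curvature $2$. Let $N\to F$ be a compact disk bundle with fiber metrics $h$, a horizontal distribution, and a function $\alpha$ satisfying (1) and (2) of Lemma~\ref{cone}. For all small $\delta>0$, the metric
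\[
g_\delta=(1+\delta\alpha)^2g_F+\delta^2h,
\]
in which the horizontal distribution is orthogonal to the fibers, has $\sec\geq1$.
\end{lemma}

\begin{proof}
Fix a point over $y_0\in F$. Take normal coordinates $y^i$ on $F$ centered at $y_0$, and trivialize $N$ near $y_0$ by parallel transport along radial geodesics. Take normal coordinates $x^a$ for $h_{y_0}$ at the given point. Then $\alpha$ depends only on $x$, and
\[
g_\delta=(1+\delta\alpha(x))^2g_F+\delta^2h_{ab}(y,x)(dx^a+A^a_idy^i)(dx^b+A^b_jdy^j),
\]
where $A^a_i(0,x)=0$. All estimates below are uniform in the point, by compactness.

We compare $g_\delta$ with the warped product $\bar g=(1+\delta\alpha)^2g_F+\delta^2h_{y_0}$. For some $c>0$ and all small $\delta$, the warped product formulas give
\begin{equation}\label{model}
\bar{\mathcal R}(\omega,\omega)\geq\tfrac32|\omega_0|^2+c\delta^{-1}|\omega_1|^2+c\delta^{-2}|\omega_2|^2
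\end{equation}
for decomposable $\omega$. Indeed, there are no cross terms, and the three terms come from $(2-|\nabla\alpha|^2)/(1+\delta\alpha)^2$, from $-\Hess\alpha$, and from the curvature of $h_{y_0}$.

Use the coordinates $y^i$ and $\xi^a=\delta x^a$. The difference $\Delta=g_\delta-\bar g$ has components
\[
\Delta_{ij}=\delta^2\,O(|y|^2),\qquad\Delta_{ia}=\delta\,O(|y|),\qquad\Delta_{ab}=O(|y|),
\]
where each $O$-term is a smooth function of $(y,x)$ independent of $\delta$. Each $\xi$-derivative costs a factor $\delta^{-1}$. At the given point the two metrics agree and their first derivatives are bounded. The only second derivatives of $\Delta$ that can be nonzero there are
\begin{gather*}
\partial_y\partial_y\Delta_{ij}=O(\delta^2),\qquad\partial_y\partial_y\Delta_{ia}=O(\delta),\qquad \partial_y\partial_\xi\Delta_{ia}=O(1),\\
\partial_y\partial_y\Delta_{ab}=O(1),\qquad\partial_y\partial_\xi\Delta_{ab}=O(\delta^{-1}).
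\end{gather*}
The terms of the curvature tensor that are quadratic in the Christoffel symbols are $O(1)$. In the purely horizontal components they involve only symbols with two horizontal lower indices, and these differ by $O(\delta)$ for the two metrics.

Consequently the components of $\mathcal R-\bar{\mathcal R}$ with $p=0,1,2,3,4$ vertical indices are, respectively,
\[
O(\delta),\quad O(1),\quad O(1),\quad O(\delta^{-1}),\quad O(1).
\]
In each case this is $O(\delta^{1/2}\cdot\delta^{-p/2})$. Therefore
\[
|(\mathcal R-\bar{\mathcal R})(\omega,\omega)|\leq O(\delta^{1/2})\bigl(|\omega_0|+\delta^{-1/2}|\omega_1|+\delta^{-1}|\omega_2|\bigr)^2.
\]
Together with \eqref{model}, this gives $\mathcal R(\omega,\omega)\geq|\omega|^2$ for small $\delta$.
\end{proof}

For $0<\lambda<\frac12$, let $X_\lambda$ be the metric completion of the open manifold $\operatorname{int}D^{k+1}\times S$ with the metric
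\[
dt^2+\sin^2t\,g_{S^k}+\lambda^2\cos^2(2t)\,g_S,\qquad0\leq t<\pi/4.
\]
The completion adds a copy of $S^k$. When $k=0$, the space $X_\lambda$ rescaled by the factor $2$ is the spherical suspension of the round $m$-sphere of radius $2\lambda$.

\begin{theorem}\label{convergence}
For each admissible family $\Theta$ there is $\lambda_0>0$ with the following property. For every $\lambda\in(0,\lambda_0]$ and every smooth $\phi:S^k\to S^k$, the manifold $M(\phi^*\Theta)$ carries $G$-invariant metrics that, as a parameter $\delta$ tends to $0$, converge to $X_\lambda$ and satisfy
\[
\vol\geq\vol X_\lambda-o(1),\qquad \sec\geq1-o(1).
\]
If $k=0$, they satisfy $\sec\geq4-o(1)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{cone} to $\Theta$ and set $\lambda_0=\beta'(R)/4$. Pull back all the data by $\phi$. Properties (1)--(3) continue to hold, \emph{with the same $\alpha$, $\beta$, and $R$}.

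On $N(\phi^*\Theta)$ use the metric $g_\delta$ with $g_F=\frac12g_{S^k}$. For $k=2$, Lemma~\ref{tube} gives $\sec\geq1$ once $\delta$ is small, depending on $\phi$. For $k=0$ the metric is just $\delta^2h$, whose curvature tends uniformly to $\infty$.

On the remaining piece $D^{k+1}\times S$ use
\[
dt^2+\sin^2t\,g_{S^k}+\lambda^2\cos^2(\gamma t)\,g_S,\qquad0\leq t\leq\pi/4,
\]
where $\gamma\in(1,2)$ is defined by $\lambda\cos(\gamma\pi/4)=\delta\beta(R)$. Thus $\gamma\to2$ as $\delta\to0$. The eigenvalues \eqref{warped} are
\[
1,\qquad1,\qquad\gamma^2,\qquad\frac{1-\lambda^2\gamma^2\sin^2\gamma t}{\lambda^2\cos^2\gamma t}\geq\gamma^2,\qquad\frac{\gamma\tan\gamma t}{\tan t}\geq\gamma^2.
\]
Here we used $\lambda\gamma<1$. When $k=0$, only the third and fourth occur.

Near the common boundary of the two pieces the metric is $ds^2+a(s)^2g_{S^k}+b(s)^2g_S$, where $s$ increases as we leave $N(\phi^*\Theta)$. The functions $a$ and $b$ are continuous, with values $1/\sqrt2$ and $\delta\beta(R)$ at the boundary. Across it,
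\[
a'\ \text{ drops from }-\frac1{2\sqrt2}\text{ to }-\frac1{\sqrt2},\qquad b'\ \text{ drops from }\beta'(R)\text{ to }\lambda\gamma\sin\frac{\gamma\pi}4>0.
\]
Both corners are concave, so we can smooth them by mollifying on a very short interval. Up to arbitrarily small errors, $a$ and $b$ are unchanged, $a'$ and $b'$ stay between their one-sided limits, and $a''$ and $b''$ are at most the larger of their one-sided limits. The first four quantities in \eqref{warped} then keep their lower bounds, up to an arbitrarily small error. The fifth is of order $1/\delta$ on this interval, because $a'<0<b'$ stay away from zero. This proves the curvature bounds.

The fibers of $N(\phi^*\Theta)$ have diameter $O(\delta)$, and its projection to $(S^k,g_F)$ is a Riemannian submersion up to a factor $1+O(\delta)$. The metrics on the other piece converge to that of $X_\lambda$. This gives the Gromov--Hausdorff convergence and the volume bound.
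\end{proof}

\section{An infinite family of involutions}\label{involutions}

From now on in this section, $k=2$ and $V=\HH^2$, with $G$ acting by left multiplication. Then $\mathcal G$ is the gauge group of the Hopf bundle $S^7\to S^4$. Evaluation at a point $x_0\in S^7$ is a fibration $\mathcal G\to G$ whose fiber is weakly equivalent to $\Omega^4S^3$. So there is an exact sequence
\[
\pi_3(\mathcal G)\longrightarrow\pi_3(G)\longrightarrow\pi_2(\Omega^4S^3)=\pi_6(S^3)=\Z/12.
\]
Hence there is an admissible family $\Theta$ for which the map $S^3\to G$, $z\mapsto\Theta_z(x_0)$, has degree $12$.

For $d\geq1$, choose $\phi_d:S^2\to S^2$ smooth of degree $d$, and put $M_d=M(\phi_d^*\Theta)$. The corresponding degree for $\phi_d^*\Theta$ is $12d$. By \eqref{two},
\[
M_d=(D^4\times S^7)\cup_{\Psi_d}(S^3\times D^8).
\]
This is a homotopy $11$-sphere. The element $-1\in G$ acts on it as an involution with fixed point set $S^3\times\{0\}$. The use of equivariant signatures to distinguish smooth actions of this kind goes back to Browder and Petrie \cite{BP}.

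\begin{proposition}\label{distinct}
If $d\neq d'$, then the involutions on $M_d$ and $M_{d'}$ are not conjugate by a diffeomorphism.
\end{proposition}

\begin{proof}
Let $\Phi$ be an orientation-preserving diffeomorphism of $S^3\times S^7$ that commutes with the free involution $(z,x)\mapsto(z,-x)$. Write $\rho(\Phi)$ for the invariant of its mapping torus. We establish four properties. In each case we apply \eqref{rho} to a $12$-manifold $W$ with $H^6(W;\Q)=0$, so that only the fixed point term contributes.

(i) \textit{We have $\rho(\Phi\Phi')=\rho(\Phi)+\rho(\Phi')$.} Take for $W$ the $S^3\times S^7$-bundle over a pair of pants with these monodromies. The base is homotopy equivalent to a graph, so $H^6(W;\Q)=0$. The involution is free.

(ii) \textit{If $\Phi$ extends to an equivariant diffeomorphism of $D^4\times S^7$, then $\rho(\Phi)=0$.} Take for $W$ the mapping torus of the extension, on which the involution is free.

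(iii) \textit{If $\Phi$ extends to an orthogonal bundle map of $S^3\times D^8$, covering any diffeomorphism of $S^3$, then $\rho(\Phi)=0$.} Again take the mapping torus of the extension. The fixed point set has dimension $4$ and codimension $8$, so its self-intersection is empty.

(iv) \textit{We have $|\rho(\Psi_d)|=16d$.} The map $\Psi_d$ is a gauge transformation of the principal bundle $S^3\times S^7\to S^3\times S^4$. Its mapping torus is thus a principal $G$-bundle over $Y=S^1\times S^3\times S^4$. Let $\zeta$ be the associated quaternionic line bundle and let $W$ be its disk bundle. Then $H^6(W;\Q)=H^6(Y;\Q)=0$. The involution extends as $-1$ on the fibers, with fixed point set $Y$.

The Euler class $e$ of $\zeta$ takes the value $\pm1$ on $S^4$ and $\pm12d$ on $S^1\times S^3$. So $\langle e^2,[Y]\rangle=\pm24d$. The self-intersection of $Y$ is the zero set $Y_0$ of a transverse section of $\zeta$. It is a $4$-manifold dual to $e$, with normal bundle $\zeta|_{Y_0}$ in $Y$. Since $Y$ is stably parallelizable and $p_1(\zeta)=\pm2e$, the signature theorem gives
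\[
\Sign(Y_0)=-\tfrac13\langle p_1(\zeta)\,e,[Y]\rangle=\pm16d.
\]

Now suppose that there is an equivariant diffeomorphism $M_d\to M_{d'}$. By uniqueness of invariant tubular neighborhoods, we may assume that it restricts to an orthogonal bundle map $\Phi_1$ of $S^3\times D^8$ and to a diffeomorphism $\Phi_2$ of $D^4\times S^7$. On the boundary,
\[
\Psi_{d'}\Phi_2=\Phi_1\Psi_d.
\]
If orientations are preserved, (i)--(iii) give $\rho(\Psi_{d'})=\rho(\Psi_d)$. Otherwise, let $\iota$ be a reflection of $\R^4$, acting on the first factor, and apply the same reasoning to
\[
(\iota\Psi_{d'}\iota^{-1})(\iota\Phi_2)=(\iota\Phi_1)\Psi_d.
\]
This gives $-\rho(\Psi_{d'})=\rho(\Psi_d)$. In both cases $d=d'$ by (iv).
\end{proof}

\section{Finitely and infinitely many orbifold diffeomorphism types}\label{mainproofs}

\begin{proof}[Proof of Theorem~\ref{finite}]
In dimension one there are only the circle and the interval, and dimension two is the theorem of \cite{PrSt}. For $n\geq3$, Theorem~\ref{homeo} divides $\iokdvn$ into finitely many orbifold homeomorphism classes. Proposition~\ref{smoothings} applies to each of them.
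\end{proof}

\begin{proof}[Proof of Corollary~\ref{spectral}]
The spectrum determines the dimension and the volume \cite{DGGW}. Together with a lower curvature bound, it gives an upper bound on the diameter \cite[Proposition 7.4]{St}. So the collection lies in some $\iokdvn$, and Theorem~\ref{finite} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{infinite}]
Let $\Theta$ and $M_d$ be as in Section~\ref{involutions}, and let $\lambda=\lambda_0$ be given by Theorem~\ref{convergence}. It does not depend on $d$. For each $d$, take $\delta$ small enough and rescale by a factor close to $1$. We obtain an invariant metric on $M_d$ with $\sec\geq1$ and volume at least $\frac12\vol X_\lambda$. Its diameter is at most $\pi$ by Myers' theorem.

Put $O_d=M_d/\{\pm1\}$ and $v=\frac14\vol X_\lambda$. Since $M_d$ is simply connected, it is the universal orbifold cover of $O_d$. An orbifold diffeomorphism $O_d\to O_{d'}$ therefore lifts to a diffeomorphism conjugating the involutions. By Proposition~\ref{distinct}, $d=d'$.

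For $n=11+j$, let $I$ be the quotient of the unit circle by a reflection, and consider $O_d\times I^j$. These orbifolds have nonnegative curvature, and their diameter and volume bounds do not depend on $d$. The points whose isotropy group contains $j$ distinct reflections form $2^j$ disjoint copies of $O_d$. An orbifold diffeomorphism preserves this set, and in charts it preserves the common fixed space of the reflections. It therefore restricts to orbifold diffeomorphisms between the copies. Hence the products are pairwise non-diffeomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
Take $k=0$ and $V=\operatorname{Im}\HH\oplus\operatorname{Im}\HH$, with $G$ acting by conjugation. Write $S^6=S(\R\oplus V)$ as the set of $(p,w)\in\operatorname{Im}\HH\times\HH$ with $|p|^2+|w|^2=1$. Define
\[
\mathbf b(p,w)=we^{\pi p}w^{-1}\quad(w\neq0),\qquad \mathbf b(p,0)=-1.
\]
This map $S^6\to G$ is smooth and satisfies $\mathbf b(qx)=q\mathbf b(x)q^{-1}$. The twisted sphere defined by the diffeomorphism $\hat{\mathbf b}$ of $S^6$ generates the group $\Z/28$ of homotopy $7$-spheres (\cite{Du}; see also \cite{ADPR}).

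At the poles $(0,\pm1)$ we have $\mathbf b=1$. Precomposing with an equivariant map that collapses small polar caps, we may assume that $\mathbf b=1$ near the poles. This changes $\hat{\mathbf b}$ only by an isotopy. The restrictions of $\mathbf b$ to the level sets of $\operatorname{Re}w$ now form a path of gauge maps $\theta_\tau$ on $S(V)$, equal to $1$ near its ends.

For $0\leq j<28$, let $\Theta^{(j)}$ be the admissible family equal to $\theta_\tau^{\,j}$ on one component of $S^0\times[0,1]$ and to $1$ on the other. Then $M(\Theta^{(j)})$ is obtained from $S^7$ by removing the disk $[0,1]\times D(V)$ and regluing it by $\hat{\mathbf b}^{\,j}$. So every homotopy $7$-sphere occurs among these manifolds.

Apply Theorem~\ref{convergence} with one $\lambda$ that works for all $28$ families, and rescale by factors tending to $2$ so that $\sec\geq1$. The limit is the spherical suspension of the round $6$-sphere of radius $2\lambda$. It has dimension $7$ and diameter $\pi$.
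\end{proof}

\end{document}
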